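\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{$(\arabic{enumi})$}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}
\baselineskip 14pt

\title[Regular towers with subexponential torsion]{Every cusped hyperbolic $3$--manifold has a\\ cofinal regular tower with subexponential torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

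\begin{abstract}
A tower of finite covers of a manifold is \emph{cofinal and regular} if the corresponding subgroups are normal and have trivial intersection.
For a hyperbolic $3$--manifold $M$, the exponential growth rate of torsion in first homology along such a tower is at most $\vol(M)/6\pi$, and it has been asked whether equality always holds.
We prove that every cusped orientable hyperbolic $3$--manifold of finite volume, and so every hyperbolic knot complement, has a cofinal regular tower whose growth rate is zero.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{introduction}

Let $M \leftarrow M_1 \leftarrow M_2 \leftarrow \cdots$ be a tower of connected finite covers of a compact $3$--manifold $M$.
The tower is \emph{cofinal} if $\bigcap_j \pi_1(M_j)=\{1\}$, and \emph{regular} if every $\pi_1(M_j)$ is normal in $\pi_1(M)$.
Write $t(M_j)=|\Tor H_1(M_j;\Z)|$.
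By a \emph{cusped hyperbolic $3$--manifold} we mean a compact, connected, orientable $3$--manifold with non-empty boundary whose interior has a complete hyperbolic metric of finite volume.

Our starting point is the following bound of L\^e.

\begin{theorem}[\cite{Le_volume}]
\label{Le_bound}
For every cofinal regular tower over a closed or cusped orientable hyperbolic $3$--manifold,
\[
\limsup_{j\to\infty}\frac{\log t(M_j)}{\vol(M_j)}\le\frac1{6\pi}.
\]
\end{theorem}

A well-known problem asks when the stronger statement
\begin{equation}
\label{expected}
\lim_{j\to\infty}\frac{\log t(M_j)}{\vol(M_j)}=\frac1{6\pi}
\end{equation}
holds; see \cite[Section~7.5]{AFW}.
Bergeron--Venkatesh \cite{BV} conjectured it for congruence towers of closed arithmetic manifolds, and L\"uck \cite[Conjecture~1.12]{Luck_growth} for all cofinal regular towers of closed manifolds.
Problem~3.6 of the K3 list \cite{K3} asks about cofinal towers over all hyperbolic $3$--manifolds of finite volume.

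Brock--Dunfield \cite{BD} found homology spheres which converge to $\mathbb H^3$ in the sense of Benjamini--Schramm, but these do not form a tower.
The closest earlier result is due to Guo \cite{Guo}.
Over the checkerboard manifold of an ideal right-angled polyhedron, he constructs a cofinal tower of link complements in $S^3$, so that $t(M_j)=1$.
Hyperbolic link complements have bounded systole \cite{AR}, whereas the systole tends to infinity in a cofinal regular tower.
So no tower of that kind is regular.
To our knowledge, it has remained open whether a cofinal regular tower over a cusped manifold can violate \eqref{expected}.

We show that this happens over every cusped manifold, and with the smallest possible limit.

\begin{theorem}
\label{main}
Every cusped hyperbolic $3$--manifold $M$ has a cofinal regular tower such that
\[
\lim_{j\to\infty}\frac{\log t(M_j)}{\vol(M_j)}=0.
\]
The tower can be chosen so that every connected finite cover of $M$ is covered by some $M_j$.
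\end{theorem}

For knot groups this reads as follows.

\begin{corollary}
\label{knots}
The group $G(K)$ of any hyperbolic knot $K$ has finite index normal subgroups $N_1\supset N_2\supset\cdots$ with trivial intersection such that
\[
\lim_{j\to\infty}\frac{\log|\Tor H_1(N_j;\Z)|}{[G(K):N_j]}=0.
\]
\end{corollary}

Theorem~\ref{main} comes from a result on Dehn fillings.
Put $G=\pi_1(M)$, let $K_n$ be the subgroup generated by the $n$-th powers of all parabolic elements, and let
\[
p_n\colon G\to\Gamma_n=G/K_n
\]
be the projection.
\emph{Throughout, $n$ runs over the factorials $1!,2!,3!,\dots$.}
For a finitely presented group $N$, put $\Lambda_N=H_1(N;\Z)/\text{torsion}$.
Let $\Delta_N\in\Z[\Lambda_N]$ be the first non-zero Alexander polynomial, i.e.\ the order of the $\Z[\Lambda_N]$--torsion submodule of $H_1(N;\Z[\Lambda_N])$.
We write $m(\cdot)$ for the logarithmic Mahler measure.

\begin{theorem}
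\label{filled}
For all large $n$ the following hold.
\begin{enumerate}
\item The first $\ell^2$--Betti number $b_1^{(2)}(\Gamma_n)$ is zero.
\item There is a finite index subgroup of $\Gamma_n$ such that $m(\Delta_N)=0$ for every finite index normal subgroup $N$ of $\Gamma_n$ contained in it.
\end{enumerate}
\end{theorem}

The strategy is taken from the proof by Ito--Motegi--Teragaito \cite{IMT} that knot groups are fully residually perfect.
They split the group along tori and perform a long Dehn filling inside one vertex group.
The edge groups survive, so the filled group still acts on a tree, and the tree shows that given elements survive.
We split along closed quasi-Fuchsian surfaces instead, and use the tree to show that the \emph{$\ell^2$--homology classes} of these surfaces survive in the cover of $M$ with deck group $\Gamma_n$.
This yields quasiconvex subgroups of $\Gamma_n$ which virtually fiber and are independent of each other.
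A non-cyclotomic factor of $\Delta_N$ would have to come from two of them at once, which is impossible.

Some other ideas are also borrowed.
The propagation of fixed points in Lemma~\ref{detect} is that of Peterson--Thom \cite{PT}; compare the use of chains of commuting elements for torsion growth in \cite{AGN}.
Describing $\ell^2$--classes by functions at infinity is in the spirit of Bourdon--Pajot \cite{BP}, and Proposition~\ref{stability} is modeled on stability of quiver representations \cite{King}.
The $\ell^2$--Betti numbers of Dehn fillings have been studied by Petrosyan--Sun \cite{PS}, whose results we do not use.

\section{Dehn filling quotients and $\ell^2$--cohomology}
\label{tools}

This section collects the known results that we use.
We regard $G$ as a Kleinian group.

\begin{theorem}
\label{filling}
Let $E\subset G$ be finite and let $J\le G$ be convex cocompact.
For all large $n$ the following hold.
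\begin{enumerate}
\item $\Gamma_n$ is hyperbolic and $p_n$ is injective on $E$ \cite{GM,Osin}.
\item $\Gamma_n$ is virtually compact special \cite[Chapters~15 and 17]{Wise}.
\item $p_n$ is injective on $J$, the image $p_n(J)$ is quasiconvex, and $p_n(E-J)$ is disjoint from $p_n(J)$ \cite[Propositions~4.3--4.5]{AGM}; see also \cite{MM}.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{special}
Let $\Gamma$ be a hyperbolic group with a compact special subgroup $\Gamma^\circ$ of finite index.
\begin{enumerate}
\item $\Gamma$ is residually finite, and every quasiconvex subgroup of $\Gamma^\circ$ is a retract of a finite index subgroup \cite{HW}.
\item If $H\le\Gamma$ is torsion-free of finite index, then every matrix over $\Z H$ has integral von Neumann rank \cite{Schreve}.
\item An infinite, finitely generated subgroup of $\Gamma$ with $b_1^{(2)}=0$ has a finite index subgroup which maps onto $\Z$ with finitely generated kernel \cite{Agol,Kielak}.
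\item If two quasiconvex subgroups have finite intersection, then any sufficiently deep finite index subgroups of them generate their free product, and this free product is quasiconvex \cite{Gitik}.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem~4]{Le_Mahler}}]
\label{Mahler}
Let $N$ be finitely presented with $\Lambda_N\ne0$, and let $N(l)$ be the kernel of $N\to\Lambda_N/l\Lambda_N$. Then
\[
\limsup_{l\to\infty}\frac{\log|\Tor H_1(N(l);\Z)|}{[N:N(l)]}\le m(\Delta_N).
\]
\end{theorem}

Finitely many convex cocompact subgroups of $G$ are called \emph{separated} if their limit sets lie in the interiors of pairwise disjoint closed round disks.
By residual finiteness we may then pass to finite index subgroups in which each non-trivial element maps the exterior of its own disk into the interior.
By Klein's combination theorem these subgroups generate a convex cocompact free product $J$.
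Moreover, distinct cosets of the factors in $J$ give disjoint translates of the convex hulls of their limit sets.

\begin{lemma}
\label{products}
Let $P,Q$ be separated and let $E\subset G$ be finite.
For all large $n$, if $a\in P$, $b\in Q$ and $p_n(ab)\in p_n(E)$, then $ab\in E$.
In particular, $p_n(P)\cap p_n(Q)=\{1\}$.
\end{lemma}

\begin{proof}
Take $J=P'\ast Q'$ as above.
Write $a=a_0a'$ and $b=b'b_0$, where $a'\in P'$, $b'\in Q'$, and $a_0,b_0$ belong to fixed finite sets of coset representatives.
Then $p_n(a'b')\in p_n(a_0^{-1}Eb_0^{-1})$.
Theorem~\ref{filling}(3), applied to the union of the sets $a_0^{-1}Eb_0^{-1}$, gives $a'b'\in a_0^{-1}Eb_0^{-1}$.
For the last assertion take $E=\{1\}$.
\end{proof}

We refer to \cite[Chapters~1, 6, 8]{Luck_book} for $\ell^2$--cohomology.
Our Hilbert modules are real, $\ell^2$--cohomology is reduced, and $\dim$ and $\tr$ are the von Neumann dimension and trace.
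Long exact sequences are weakly exact.
Induction to a larger group preserves dimensions, kernels and closures of images.
The rank of the map induced on cohomology by a map of finite free complexes is an integer linear combination of ranks of matrices over the group ring, namely the differentials of the two complexes and of the mapping cone.

We sometimes use coefficients in the algebra $\cU=\cU(\Gamma)$ of affiliated operators.
Dimensions and ranks are then the same, and a cohomology group or map of dimension or rank zero is zero.
An element of $\Gamma$ of infinite order fixes no non-zero vector of $\cU$.

\section{Decomposing a finite cover along surfaces}
\label{decomposing}

\subsection{Surfaces which detect cohomology classes}

A \emph{surface subgroup} will mean a convex cocompact quasi-Fuchsian subgroup of $G$ which preserves both components of its domain of discontinuity.
We need the following facts.
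\begin{itemize}
\item Every open annulus bounded by two disjoint round circles contains, as an essential curve, the limit circle of a surface subgroup \cite{CF,KW}.
\item Two surface subgroups whose limit circles meet have non-trivial intersection \cite{SS}.
\item For surface subgroups $R,R'$, the elements $g$ for which the convex hulls of the limit circles of $R$ and $gR'g^{-1}$ meet form finitely many double cosets $RgR'$. This follows from cocompactness.
\end{itemize}

\begin{lemma}
\label{detect}
There are a finite set $\cP$ of separated pairs of surface subgroups, and a finite set $C$ of non-trivial elements of these subgroups, with the following property.

Let $N$ be a finite index normal subgroup of $G$, and let $V$ be an $N$--module.
Suppose that no element $gc^lg^{-1}\in N$, with $g\in G$, $c\in C$ and $l\ne0$, fixes a non-zero vector of $V$.
Then for each non-zero $u\in H^1(N;V)$ there are $(P,Q)\in\cP$ and $g\in G$ such that $u$ is non-zero on every finite index subgroup of $gPg^{-1}\cap N$ and of $gQg^{-1}\cap N$.
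\end{lemma}

\begin{proof}
Call a family of surface subgroups \emph{connected} if any two members are joined by a finite sequence of members in which consecutive limit circles meet.

Fix a round circle.
For each element $g$ of a finite generating set of $G$, join this circle to its $g$--translate by a finite chain of round circles, with consecutive ones crossing transversely.
Approximating these circles by limit circles, we obtain a finite family $\mathcal F$ of surface subgroups whose $G$--conjugates form a connected family.

For $P\in\mathcal F$, repeat the construction with generators of $P$, using circles that bound closed disks in one component of the domain of discontinuity of $P$.
We obtain a finite family $\mathcal F(P)$, each member of which is separated from $P$, whose $P$--conjugates form a connected family.
Put
\[
\cP=\{(P,Q)\mid P\in\mathcal F,\ Q\in\mathcal F(P)\}.
\]
For subgroups $R,R'$ occurring in $\cP$, possibly equal, there are finitely many non-trivial intersections $R\cap gR'g^{-1}$ up to conjugacy.
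Let $C$ contain one non-trivial element of each.

A cocycle representing $u$ defines an affine action of $N$ on $V$ without a fixed point.
Call a conjugate $R$ of a subgroup occurring in $\cP$ \emph{elliptic} if some finite index subgroup of $R\cap N$ has a fixed point.
By the assumption on $V$, this point is unique and depends only on $R$.
For the same reason, two elliptic subgroups whose limit circles meet have the same fixed point.

If all conjugates of members of $\mathcal F$ were elliptic, their common fixed point would be fixed by $N$.
So some $gPg^{-1}$ with $P\in\mathcal F$ is not elliptic.
If $gpQp^{-1}g^{-1}$ were elliptic for all $p\in P$ and $Q\in\mathcal F(P)$, the common fixed point would be fixed by $gPg^{-1}\cap N$.
So one of these subgroups is not elliptic, and we replace $g$ by $gp$.
\end{proof}

We fix $\cP$ and $C$ from now on.
By Theorem~\ref{filling}(3), the elements of $C$ have infinite order in $\Gamma_n$ for large $n$.

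\subsection{The decomposition}

\begin{proposition}
\label{cover}
There is a finite cover $M_*$ of $M$, with group $G_*$ and boundary $T$, which contains disjoint closed embedded surfaces $F_1,\dots,F_k$ whose groups $R_1,\dots,R_k$ are surface subgroups, such that:
\begin{enumerate}
\item Every subgroup occurring in $\cP$ has a finite index subgroup conjugate in $G$ to some $R_i$.
\item For large $n$ we have $K_n\le G_*$, and for each $i$ there is a retraction $G_*\to R_i$ which kills $K_n$.
\item The manifold $X$ obtained by cutting $M_*$ along $F=\bigcup_iF_i$ is connected, and $X-T$ has a complete hyperbolic metric of finite volume with totally geodesic boundary.
\end{enumerate}
\end{proposition}

\begin{proof}
Conjugate the subgroups occurring in $\cP$ by high powers of suitable loxodromic elements so that they become separated.
Pass to finite index subgroups $R_i$ as in Klein's theorem, and put $J=R_1\ast\cdots\ast R_k$.
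Choose $n_0$ for which Theorem~\ref{filling} applies to $J$.
After shrinking the $R_i$ once more, $p_{n_0}(J)$ lies in a compact special subgroup of finite index.
By Theorem~\ref{special}(1), $J$ is a retract of a finite index subgroup $G_*$ of $G$, under a retraction that kills $K_{n_0}$.
Since $J$ is torsion-free, this retraction kills all parabolic elements of $G_*$.

Being a virtual retract of a residually finite group, $J$ is separable.
Apart from the trivial double cosets $R_i$, the finitely many double cosets $R_igR_j$ for which convex hulls meet are disjoint from $J$.
Shrink $G_*$, keeping $J$ inside it, so that it misses them.
Then distinct cosets of the $R_i$ in $G_*$ give disjoint convex hulls.
Invariant planes in these hulls project to disjoint embedded surfaces $F_i$, and distinct lifts to $\mathbb H^3$ have stabilizers with trivial intersection.
Assertions (1) and (2) now hold.

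The retraction sends the classes $[F_i]$ to a basis of $H_2(J;\Z)$ and kills $H_2(T;\Z)$.
Hence $X$ is connected.
It is irreducible and atoroidal, and its boundary is incompressible.
An essential annulus in $X$ would give either a non-trivial element stabilizing two distinct lifts of the surfaces, or a parabolic element in some $R_i$, or an essential annulus in $M_*$.
None of these exists.
So (3) follows from Thurston's hyperbolization theorem \cite{Thurston}, applied to the double of $X$ along $\partial X-T$.
\end{proof}

Put $\pi=\pi_1(X)$, $\pi_n=p_n(\pi)$, and
\[
h=-\chi(X)=\sum_{i=1}^k|\chi(F_i)|.
\]
The group $G_*$ splits as a graph of groups with the single vertex group $\pi$ and edge groups $R_i$.
Every generator of $K_n$ is conjugate in $G_*$ into $\pi$, so the filling takes place inside the vertex group.
For large $n$ the edge groups survive by Theorem~\ref{filling}(3).
Therefore, as in \cite{IMT}, $p_n(G_*)$ splits over the same graph, with vertex group $\pi_n$ and the same edge groups.

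\section{Boundary values of $\ell^2$--cocycles}
\label{boundary}

Let $S_1,\dots,S_{2k}\le\pi$ be the groups of the components of $\partial X-T$.
Conjugating by high powers of loxodromic elements of $\pi$, we choose them to be separated as subgroups of $G$.

The metric of Proposition~\ref{cover}(3) gives a second Kleinian action of $\pi$, which is the one used in this section.
Its limit set has measure zero, since the action is geometrically finite.
Its domain of discontinuity $\Omega$ is a union of round disks with disjoint closures, which we identify with the boundary planes of the universal cover of $X-T$.
For such a disk $D$, let $\cH_D$ be the space of square-integrable harmonic $1$--forms on $D$.
By \cite{Dodziuk}, integration identifies $\cH_D$ with the first cellular $\ell^2$--cohomology of the plane.
Let $D_a$ be the disk stabilized by $S_a$, and write $\cH_a=\cH_{D_a}$.

Let $B$ be $\pi$ or $\pi_n$, and let $X_B$ be the cover of $X$ with deck group $B$.
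Put
\[
\cH(B)=\bigoplus_{a=1}^{2k}\mathrm{Ind}_{S_a}^{B}\cH_a .
\]
This Hilbert $B$--module has dimension $2h$, and it has one summand for each plane lying over $\partial X-T$.
Let $L(B)\subset\cH(B)$ be the closure of the space of boundary values of $\ell^2$--cocycles of degree one on $X_B$.
Denote by $\Pi$ and $\Pi^n$ the orthogonal projections onto $L(\pi)$ and $L(\pi_n)$.
Their blocks from $\cH_b$ to $\cH_a$ are denoted by $\Pi_{ab}$ and $\Pi^n_{ab}$.

\subsection{The unfilled vertex group}

\begin{lemma}
\label{blocks}
We have $\Pi_{aa}=\frac12\,\mathrm{Id}$.
For $a\ne b$, choose a coordinate in which $D_b=\{|z|<1\}$ and $D_a=\{|z|>\rho\}$, where $\rho>1$.
Then, after complexification,
\[
\Pi_{ab}\,d(z^l)=\tfrac12\,d(\bar z^{-l})\qquad(l\ge1).
\]
In particular, $\Pi_{ab}$ is injective and of trace class.
The eigenspaces of $\Pi_{ab}^*\Pi_{ab}$ are the real planes spanned by $d\,\mathrm{Re}(z^l)$ and $d\,\mathrm{Im}(z^l)$, with eigenvalues $\rho^{-2l}/4$.
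\end{lemma}

\begin{proof}
The space of square-integrable $1$--forms on $S^2$ is the orthogonal sum of the corresponding spaces for the disks of $\Omega$.
Let $\mathcal E$ be the closure of $dC^\infty(S^2)$ in this space.
The orthogonal complement of $\cH(\pi)$ is the closed span of the forms $d\varphi$ and $\ast d\varphi$, where $\varphi$ has compact support in $\Omega$.
The first kind lie in $\mathcal E$ and the second kind lie in $\mathcal E^\perp$.
So the projections onto $\mathcal E$ and $\cH(\pi)$ commute.
Put $L'=\mathcal E\cap\cH(\pi)$.

Let $\omega$ equal $d(z^l)$ on the unit disk and zero outside.
Let $f$ equal $z^l/2$ on the unit disk and $\bar z^{-l}/2$ outside.
Then $df\in\mathcal E$.
By Green's formula $\omega-df$ is orthogonal to $\mathcal E$, because the two boundary terms on the unit circle cancel.
Thus $df$ is the projection of $\omega$ to $\mathcal E$.
So the projection onto $L'$ has the stated blocks, and its diagonal blocks give $\dim L'=h$.

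It remains to prove $L'=L(\pi)$.
Map the vertices of $X_\pi$ equivariantly to $\Omega$, extending the identification on the boundary planes.
Any $f\in C^\infty(S^2)$ then gives a function on the vertices.
Its coboundary is square-summable.
Indeed, for $x,y\in\Omega$ we have, in the chordal metric,
\[
\sum_{\gamma\in\pi}|\gamma x-\gamma y|^2
=|x-y|^2\sum_{\gamma\in\pi}|\gamma'(x)|\,|\gamma'(y)|<\infty ,
\]
since $\sum_\gamma|\gamma'(x)|^2$ is comparable to the total area of the disjoint translates of a small disk about $x$.
The boundary value of this cocycle is the projection of $df$ to $\cH(\pi)$.
Hence $L'\subset L(\pi)$.
On the other hand, $\dim L(\pi)\le b_1^{(2)}(\pi)=-\chi(X)=h$ by \cite{LL}.
So $L'=L(\pi)$.
\end{proof}

\begin{lemma}
\label{irreducible}
For each $a$, let $q_a$ be an $S_a$--equivariant self-adjoint operator on $\cH_a$ with $0\le q_a\le1$.
If $(1-q_a)\Pi_{ab}q_b=0$ whenever $a\ne b$, then either all $q_a$ are $0$ or all $q_a$ are $1$.
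\end{lemma}

\begin{proof}
The adjoint of the relation for $(b,a)$ is $q_a\Pi_{ab}(1-q_b)=0$.
Therefore
\begin{equation}
\label{intertwine}
q_a\Pi_{ab}=q_a\Pi_{ab}q_b=\Pi_{ab}q_b .
\end{equation}
Since $\Pi_{ab}$ is injective, $q_b$ is a projection.
It commutes with $\Pi_{ab}^*\Pi_{ab}$.

Use the coordinate of Lemma~\ref{blocks}, and identify $\cH_b$ with the Bergman space of the unit disk by $f\mapsto\mathrm{Re}(f\,dz)$.
The real-linear operator $q_b$ commutes with the projections onto the complex lines $\C z^l$, $l\ge0$.
By equivariance it also commutes with the projection $E_x$ onto $\C k_x$, where $k_x(z)=(1-\bar xz)^{-2}$ and $x$ is any point of the $S_b$--orbit of $0$.

Choose $x,y$ in this orbit such that $x\bar y$ is not real.
The operator $E_0E_xE_yE_0$ acts on the constant functions as a positive multiple of $(1-x\bar y)^{-2}$, which is not real.
So it preserves no real line of constants, and $q_b$ is $0$ or $1$ on the constants.
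After replacing $q_b$ by $1-q_b$ if necessary, assume that $\im q_b$ contains the constants.
Applying $E_x$, we see that it contains $\C k_x$.
All Taylor coefficients of $k_x$ are non-zero, so it contains every $\C z^l$.
Thus each $q_b$ is $0$ or $1$, and by \eqref{intertwine} the value does not depend on $b$.
\end{proof}

\subsection{The filled vertex group}

\begin{proposition}
\label{stability}
Fix $d$ with $0<d<h$.
For all large $n$ the following holds.
If $W_a\subset\cH_a$ are closed $S_a$--invariant subspaces with $\sum_a\dim W_a=2d$, then
\[
\dim\Bigl(L(\pi_n)\cap\bigoplus_a\mathrm{Ind}_{S_a}^{\pi_n}W_a\Bigr)<d .
\]
\end{proposition}

\begin{proof}
We first compare $\Pi^n$ with $\Pi$.
Embed each $\cH_a$ isometrically and equivariantly in a finite power of $\ell^2(S_a)$.
Equivariant operators are then matrices over the group von Neumann algebra, and $\|\Theta\|_2^2=\tr(\Theta^*\Theta)$ is the sum of the squares of all their coefficients.

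For uniformly bounded operators $\Theta_n$ over $\pi_n$ and an operator $\Theta$ over $\pi$, write $\Theta_n\to\Theta$ if for each $\varepsilon>0$ there is a matrix $\Theta'$ over $\mathbb R\pi$ such that
\[
\|\Theta-\Theta'\|_2<\varepsilon
\quad\text{and}\quad
\|\Theta_n-p_n(\Theta')\|_2<\varepsilon\ \text{ for large }n.
\]
Since $p_n$ is eventually injective on each finite set, this convergence implies convergence of traces.
It is compatible with sums, products and adjoints, and hence with continuous functional calculus.
An operator induced from $S_a$ converges to itself.

Suppose that $\Theta_n\to\Theta$ and that the ranks also converge.
Then the spectral measures of $\Theta_n^*\Theta_n$ converge weakly and their atoms at $0$ converge.
So their masses on $(0,\varepsilon)$ are small when $\varepsilon$ is small and $n$ is large.
It follows that the kernel projections converge.
The same argument for adjoints shows that the image projections converge.

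The groups $\pi_n$ are residually finite, and the kernels $K_n\cap\pi$ are nested with trivial intersection.
By L\"uck's approximation theorem \cite{Luck_approx} and a diagonal argument, the rank over $\pi_n$ of any matrix over $\Z\pi$ converges to its rank over $\pi$.
In particular $\dim L(\pi_n)\to\dim L(\pi)$.
Apply the previous paragraph first to the coboundary operator, and then to the projection onto cocycles followed by the boundary value map.
We obtain $\Pi^n\to\Pi$.

For $a\ne b$, the images of $S_a$ and $S_b$ in $\pi_n$ intersect trivially for large $n$, by Lemma~\ref{products}.
So each coefficient of an operator $\Theta$ occurs at most once in its block $\Theta_{ab}$, and the Hilbert--Schmidt norm satisfies
\begin{equation}
\label{HS}
\|\Theta_{ab}\|_{\mathrm{HS}}\le\|\Theta\|_2 .
\end{equation}
The same lemma shows that, for a fixed matrix $\Theta'$ over $\mathbb R\pi$ and large $n$, the blocks of $p_n(\Theta')$ are equal to those of $\Theta'$.
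This includes the diagonal blocks.
Hence
\begin{equation}
\label{convergence}
\|\Pi^n_{ab}-\Pi_{ab}\|_{\mathrm{HS}}\to0\quad(a\ne b),
\qquad
\|\Pi^n_{aa}-\tfrac12\|_2\to0 .
\end{equation}

Now suppose that the proposition fails for infinitely many $n$.
For these $n$, let $q^n_a$ be the projection onto the offending subspace $W_a$, and let $q^n$ be the induced projection on $\cH(\pi_n)$.
The trace of $q^n\Pi^nq^n$ involves only diagonal blocks, so it tends to $d$ by \eqref{convergence}.
This positive operator is the identity on a submodule of dimension at least $d$.
Therefore
\[
\|(1-q^n)\Pi^nq^n\|_2^2
=\tr(q^n\Pi^nq^n)-\tr\bigl((q^n\Pi^nq^n)^2\bigr)
\le\tr(q^n\Pi^nq^n)-d\longrightarrow0 .
\]
By \eqref{HS} and \eqref{convergence}, for $a\ne b$ the ordinary trace
\[
\mathrm{Tr}\bigl(\Pi_{ab}^*(1-q^n_a)\Pi_{ab}q^n_b\bigr)
=\|(1-q^n_a)\Pi_{ab}q^n_b\|_{\mathrm{HS}}^2
\]
tends to zero.

Pass to a subsequence along which each $q^n_a$ converges weakly to an equivariant operator $q_a$ with $0\le q_a\le1$.
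Approximating $\Pi_{ab}$ by operators of finite rank, we obtain $\mathrm{Tr}(\Pi_{ab}^*(1-q_a)\Pi_{ab}q_b)=0$.
Thus $(1-q_a)^{1/2}\Pi_{ab}q_b^{1/2}=0$, and Lemma~\ref{irreducible} shows that $\sum_a\tr q_a$ is $0$ or $2h$.
But $\tr$ is weakly continuous, so this sum equals $2d$.
This is a contradiction.
\end{proof}

\section{Survival of the homology of a surface under Dehn filling}
\label{survival}

In this section $n$ is large, $\Gamma=\Gamma_n$ and $\Gamma_*=p_n(G_*)$.
We identify the surface subgroups in question with their images in $\Gamma$.
Let $\widehat M$ be the cover of $M$ with deck group $\Gamma$.

The graph $\cT$ dual to the preimage of $F$ in $\widehat M$ is the Bass--Serre tree of the splitting of $\Gamma_*$.
A vertex $v$ of $\cT$ corresponds to a copy of $X_{\pi_n}$.
Let $\cL_v$ be the space of $\ell^2$--cocycles of degree one on this copy which vanish over $T$.
An edge $e$ corresponds to a plane, and we let $\cH_e$ be its first cellular $\ell^2$--cohomology.
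Form the Hilbert sums
\[
\cL=\bigoplus_v\cL_v,\qquad \cH=\bigoplus_e\cH_e .
\]

Coorient $F$.
An element $x\in\cL$ has two boundary values $x_e^+,x_e^-\in\cH_e$, one from each side of the plane $e$.
Define the \emph{jump operator}
\[
A\colon\cL\to\cH,\qquad (Ax)_e=x_e^+-x_e^- ,
\]
and let $I$ be the closure of its image.
By the Mayer--Vietoris sequence of $(M_*,T)$ cut along $F$, the space $I$ is the kernel of the connecting map
\[
\partial\colon\cH=H^1(F;\ell^2\Gamma_*)\longrightarrow H^2(M_*,T;\ell^2\Gamma_*).
\]
Under Poincar\'e duality, $\partial$ is the map on first homology induced by $F\subset M_*$.

Put $W_e=\cH_e\cap I$.
These are the classes on the single plane $e$ which die in $\widehat M$.
Let
\[
W=\bigoplus_eW_e\subset I,\qquad d=\dim_{\Gamma_*}W\in[0,h].
\]
We will show that $d=0$.
The first step is where the tree is used.

\begin{lemma}
\label{flow}
If $x\in\cL$ and $Ax\in W$, then $x_e^+,x_e^-\in W_e$ for every edge $e$.
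\end{lemma}

\begin{proof}
Let $y\in\cH$ be orthogonal to $I$.
Each component $y_e$ is orthogonal to $W_e$, so we may define
\[
\Phi(e)=\langle x_e^+,y_e\rangle=\langle x_e^-,y_e\rangle .
\]
By the Cauchy--Schwarz inequality, $\sum_e|\Phi(e)|<\infty$.
The signed sum of $\Phi$ over the edges at a vertex $v$ equals $\langle Ax_v,y\rangle=0$, where $x_v\in\cL_v$ is the component of $x$ at $v$.

Add these identities over all vertices on one side of an edge $e$.
The sum converges absolutely.
Since $\cT$ is a tree, all terms cancel except $\pm\Phi(e)$.
Hence $\Phi(e)=0$.
As $y$ was arbitrary, $x_e^\pm\in\cH_e\cap I$.
\end{proof}

\begin{lemma}
\label{integer}
Let $e$ be the edge stabilized by $R_i$.
There is a torsion-free finite index subgroup $H\le\Gamma_*$ containing $R_i$ such that
\[
I\cap\bigoplus_{e'\in He}\cH_{e'}=\bigoplus_{e'\in He}W_{e'} .
\]
Moreover, $d$ is an integer.
\end{lemma}

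\begin{proof}
Let $r\colon\Gamma_*\to R_i$ be the retraction given by Proposition~\ref{cover}(2).
Consider the subgroups $H=(\Gamma'\cap\ker r)\rtimes R_i$, where $\Gamma'$ runs over the torsion-free finite index normal subgroups of $\Gamma_*$.
They are torsion-free and of finite index.
They form a directed family, whose intersection is $R_i$ by residual finiteness.

Denote the left side of the asserted equality by $I_H$.
It is the kernel of the restriction of $\partial$ to the planes in $He$.
This restriction is induced by a map of finite free $\Z H$--complexes.
So $\dim_HI_H$ is a non-negative integer by Theorem~\ref{special}(2).
Choose $H$ for which it is smallest.

For $H'\le H$ in the family, $I_H$ contains $\bigoplus_{\gamma\in H/H'}\gamma I_{H'}$.
This submodule has $H$--dimension $\dim_{H'}I_{H'}\ge\dim_HI_H$, so it equals $I_H$.
Hence $I_H$ is invariant under the projection onto the planes in $H'e$.
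As $H'$ decreases, these projections converge strongly to the projection onto $\cH_e$.
It follows that $I_H=\bigoplus_{e'\in He}W_{e'}$.
In particular, $\dim_{R_i}W_e=\dim_HI_H$ is an integer, and $d$ is the sum of these integers over $i$.
\end{proof}

The next lemma is the reason that $M$ must have a cusp.

\begin{lemma}
\label{cusp}
We have $d<h$.
\end{lemma}

\begin{proof}
The cusp groups have finite image in $\Gamma$, so $H_2(\partial M;\cU)\ne0$.
Since $H_3(M,\partial M;\cU)\cong H^0(M;\cU)=0$, this group injects into $H_2(M;\cU)$.
The homology of $M$ with coefficients in $\cU$ vanishes in degrees $0$ and $3$, and $\chi(M)=0$.
Hence $H^1(G;\cU)\ne0$.

By Lemma~\ref{detect} with $N=G$ and Proposition~\ref{cover}(1), a non-zero class in $H^1(G;\cU)$ is non-zero on some $R_i$.
So $H^1(M_*;\cU)\to H^1(F;\cU)$ has positive rank.
The corresponding map on homology has the same rank, and therefore $\partial\ne0$.
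Thus $d\le\dim I<h$.
\end{proof}

\begin{proposition}
\label{survive}
For all large $n$ we have $W=0$.
\end{proposition}

\begin{proof}
Let $\cL'=A^{-1}(W)$, which is the kernel of $A$ followed by the projection onto $W^\perp$.
Since $W\subset I$, that composite has rank $\dim I-d$.
Hence the restriction of $A$ to $\cL'$ has rank $d$.
So the boundary values $(x_e^+,x_e^-)_e$ of the elements $x\in\cL'$ span a module of dimension at least $d$.
By Lemma~\ref{flow}, this module lies in $W\oplus W$.

Each boundary plane of $X_{\pi_n}$ is a plane $e$, so the spaces $W_e$ determine invariant subspaces $W_a\subset\cH_a$.
Each $F_i$ occurs twice in $\partial X$, and hence $\sum_a\dim W_a=2d$.
The module above is contained in the one induced from $L(\pi_n)\cap\bigoplus_a\mathrm{Ind}_{S_a}^{\pi_n}W_a$.
So this intersection has dimension at least $d$.

For large $n$, Proposition~\ref{stability} excludes each of the values $d=1,\dots,h-1$.
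By Lemmas~\ref{integer} and \ref{cusp}, the only remaining value is $d=0$.
\end{proof}

\begin{corollary}
\label{vanishing}
For all large $n$ we have $b_1^{(2)}(\Gamma)=0$.
Moreover, for each $i$ and each side of the plane in $\widehat M$ stabilized by $R_i$, there is a quasiconvex subgroup $Y\le\Gamma$ which contains $R_i$, has an orbit lying in that side, and satisfies $b_1^{(2)}(Y)=0$.
\end{corollary}

\begin{proof}
Finite groups have no first cohomology with coefficients in $\cU$, and $K_n$ is generated by peripheral elements.
So for a finite index subgroup $H\le\Gamma$, with corresponding cover $M_H$, the group $H^1(H;\cU)$ is the image of $H^1(M_H,\partial M_H;\cU)$ in $H^1(M_H;\cU)$.

An $\ell^2$--cocycle on $(\widehat M,\partial\widehat M)$ gives an element of $\ker A$.
By Lemma~\ref{flow} and Proposition~\ref{survive}, all of its boundary values vanish.
Thus $H^1(M_*,T;\cU)\to H^1(F;\cU)$ is zero, and every class in $H^1(\Gamma;\cU)$ vanishes on every $R_i$.
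Lemma~\ref{detect} then gives $H^1(\Gamma;\cU)=0$.

Take $H$ as in Lemma~\ref{integer}.
Cut $M_H$ along the lift of $F_i$ with group $R_i$, and call the result $X_H$.
Consider the Mayer--Vietoris sequence with coefficients in $\cU$:
\[
H^1(M_H,\partial M_H)\to H^1(X_H,\partial M_H)\to H^1(F_i)\to H^2(M_H,\partial M_H).
\]
By Lemma~\ref{integer} and Proposition~\ref{survive}, the last map is injective.
Hence the first map is surjective.

Let $Y$ be the image in $H$ of the group of the component of $X_H$ on the chosen side, based so that it contains $R_i$.
A class in $H^1(Y;\cU)$ pulls back injectively to that component and vanishes on its boundary tori.
So it comes from $H^1(X_H,\partial M_H)$, and therefore from $H^1(H;\cU)=0$.
Thus $b_1^{(2)}(Y)=0$.

The group $Y$ preserves a region of $\widehat M$ adjacent to the plane on the chosen side.
It is a vertex group of a splitting of the hyperbolic group $H$ over the quasiconvex subgroup $R_i$, so it is quasiconvex \cite[Proposition~1.2]{Bowditch}.
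\end{proof}

\begin{lemma}
\label{independent}
For all large $n$ and each $(P,Q)\in\cP$, there are quasiconvex subgroups $Y_P,Y_Q\le\Gamma$ with $b_1^{(2)}=0$ which contain finite index subgroups of $P$ and $Q$, respectively, and have finite intersection.
\end{lemma}

\begin{proof}
By Proposition~\ref{cover}(1), finite index subgroups of $P$ and $Q$ act cocompactly on $\Gamma$--translates $\Sigma_P$ and $\Sigma_Q$ of the planes in Corollary~\ref{vanishing}.
Each of these planes separates $\widehat M$.
By Lemma~\ref{products}, $P$ and $Q$ intersect trivially in $\Gamma$.
So any two bounded neighborhoods of $\Sigma_P$ and $\Sigma_Q$ have bounded intersection.

A plane has one end.
Hence there are closed sides $O_P$ of $\Sigma_P$ and $O_Q$ of $\Sigma_Q$ such that $O_P\cap\Sigma_Q$ and $O_Q\cap\Sigma_P$ are compact.
Then $O_P\cap O_Q$ has compact frontier and unbounded complement.
The group $\Gamma$ has one end, because it contains a surface group and $b_1^{(2)}(\Gamma)=0$.
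Therefore $O_P\cap O_Q$ is compact.

Let $Y_P,Y_Q$ be the subgroups given by Corollary~\ref{vanishing} for these two sides.
Choose a path $\sigma$ from a point whose $Y_P$--orbit lies in $O_P$ to a point whose $Y_Q$--orbit lies in $O_Q$.
For $y\in Y_P\cap Y_Q$, the path $y\sigma$ starts in $O_P$ and ends in $O_Q$.
So either it meets both planes, or one of its endpoints lies in $O_P\cap O_Q$.
In both cases it lies in a fixed bounded set.
Hence $Y_P\cap Y_Q$ is finite.
\end{proof}

\section{Proofs of Theorems~\ref{filled} and \ref{main}}
\label{proofs}

\subsection{Proof of Theorem~\ref{filled}}

Assertion (1) is part of Corollary~\ref{vanishing}, so we prove (2).

Let $(P,Q)\in\cP$, and take $Y_P,Y_Q$ from Lemma~\ref{independent}.
By Theorem~\ref{special}(3), (4) and (1), they have finite index subgroups which map onto $\Z$ with finitely generated kernels, and whose free product is a retract of a finite index subgroup of $\Gamma$.
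Extend each of the two maps to $\Z$ by zero on the other free factor, and compose with the retraction.
Similarly, for $c\in C$, some power of $c$ generates an infinite cyclic retract of a finite index subgroup of $\Gamma$.

Let $N$ be a finite index normal subgroup of $\Gamma$ contained in the domains of these finitely many retractions.
Put $\Lambda=\Lambda_N$, and let $s$ be its rank.
Restricting to $N$ and conjugating, we obtain the following properties.

\smallskip
$(\ast)$ Let $(P,Q)\in\cP$ and $g\in\Gamma$, and put $Y=gY_Pg^{-1}\cap N$ and $Y'=gY_Qg^{-1}\cap N$.
There are $\zeta,\zeta'\colon N\to\Z$ such that $\zeta(Y')=\zeta'(Y)=0$, while $\zeta|_Y$ and $\zeta'|_{Y'}$ are non-zero and have finitely generated kernels.

\smallskip
$(\ast\ast)$ Every element $gc^lg^{-1}\in N$, with $g\in\Gamma$, $c\in C$ and $l\ne0$, is non-trivial in $\Lambda$.

\smallskip
Let $f\in\Z[\Lambda]$ be an irreducible factor of $\Delta_N$, possibly a prime number.
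Let $\Bbbk$ be the field of fractions of $\Z[\Lambda]/(f)$, and let $\chi\colon\Lambda\to\Bbbk^\times$ be the tautological character.
We claim that $\chi$ is not injective.
Granting this, $f$ divides $\lambda-1$ for some non-trivial $\lambda\in\Lambda$.
Since $m$ is additive and non-negative on $\Z[\Lambda]-\{0\}$, and $m(\lambda-1)=0$, we get $m(f)=0$.
Hence $m(\Delta_N)=0$.

Suppose that $\chi$ is injective.
After localization at $(f)$, the module $H_0(N;\Z[\Lambda])$ vanishes, while $H_1(N;\Z[\Lambda])$ does not.
By Nakayama's lemma and universal coefficients, $H_1(N;\chi)\ne0$.
Dually, $H^1(N;\psi)\ne0$ for $\psi=\chi^{-1}$.

Pull a non-zero class back to $p_n^{-1}(N)$, where it is still non-zero.
By $(\ast\ast)$ and the injectivity of $\psi$, Lemma~\ref{detect} applies.
It gives $Y$ and $Y'$ as in $(\ast)$ such that $\psi$ belongs to
\[
Z=\{\theta\in\mathrm{Hom}(\Lambda,\overline{\Bbbk}^{\times})\mid H^1(Y;\theta)\ne0\text{ and }H^1(Y';\theta)\ne0\}.
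\]
This is a Zariski closed subset of an $s$--dimensional torus, and it is defined over the prime field.

Fix a character $\theta$, and consider the characters $\theta\alpha^\zeta\beta^{\zeta'}$ with $\alpha,\beta\in\overline{\Bbbk}^{\times}$.
Their restrictions to $Y$ do not depend on $\beta$.
Since $\ker(\zeta|_Y)$ is finitely generated, its cohomology with coefficients in $\theta$ is finite-dimensional in degrees $0$ and $1$.
By the Wang sequence, $H^1(Y;\theta\alpha^\zeta)\ne0$ for only finitely many $\alpha$.
In the same way, the condition on $Y'$ allows only finitely many $\beta$.

Thus the map $(\theta,\alpha,\beta)\mapsto\theta\alpha^\zeta\beta^{\zeta'}$ from $Z\times(\overline{\Bbbk}^{\times})^2$ to the torus has finite fibers, and $\dim Z\le s-2$.
But the coordinates of $\psi\in Z$ generate $\Bbbk$, which has transcendence degree at least $s-1$ over its prime field.
This contradiction proves the claim.
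\qed

\subsection{Proof of Theorem~\ref{main}}

Let $G'$ be a finite index normal subgroup of $G$, and let $\varepsilon>0$.
We first find a regular cover $M'$ of $M$ such that
\begin{equation}
\label{step}
\pi_1(M')\le G'\quad\text{and}\quad\log t(M')\le\varepsilon\,[G:\pi_1(M')].
\end{equation}

Take $n$ so large that $K_n\le G'$ and Theorem~\ref{filled} holds.
Choose a torsion-free finite index normal subgroup $N$ of $\Gamma_n$, contained in $p_n(G')$, as in the preceding proof.
Then $m(\Delta_N)=0$, and $\Lambda_N\ne0$ by $(\ast\ast)$.
The subgroups $N(l)$ of Theorem~\ref{Mahler} are characteristic in $N$.
So the covers $M(l)$ of $M$ with groups $p_n^{-1}(N(l))$ are regular.

Cusp groups have finite image in $\Gamma_n$, and $N(l)$ is torsion-free.
Hence every peripheral element of $\pi_1(M(l))$ lies in $K_n$.
Conversely, $K_n$ is generated by such elements.
Therefore $H_1(N(l);\Z)$ is the cokernel of $H_1(\partial M(l);\Z)\to H_1(M(l);\Z)$.
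This cokernel embeds in $H_1(M(l),\partial M(l);\Z)$ with torsion-free quotient.
By Poincar\'e duality and universal coefficients,
\[
\Tor H_1(N(l);\Z)\cong\Tor H^2(M(l);\Z)\cong\Tor H_1(M(l);\Z).
\]
Theorem~\ref{Mahler} now shows that $M'=M(l)$ satisfies \eqref{step} for large $l$.

Finally, enumerate the finite index normal subgroups of $G$ as $G_1,G_2,\dots$, and put $M_0=M$.
Choose $M_j$ inductively by \eqref{step}, with $G'=\pi_1(M_{j-1})\cap G_j$ and $\varepsilon=1/j$.
Every connected finite cover of $M$ is then covered by some $M_j$.
Since $G$ is residually finite, the tower is cofinal.
\qed

\medskip

Corollary~\ref{knots} is the case where $M$ is the exterior of $K$.

\subsection{Remark on other towers}

Theorem~\ref{main} shows that \eqref{expected} cannot follow from cofinality and regularity, for any cusped manifold.
It does not conflict with L\^e's conjecture \cite[Conjecture~1]{Le_volume} that the rate $1/6\pi$ is attained along \emph{some} sequence of regular covers, and it makes no assertion about congruence towers.
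The proof also says nothing about closed manifolds, because Lemma~\ref{cusp} relies on the compact boundary tori of $\widehat M$.

\end{document}
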